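# Large deviations of the Airy line ensemble and the directed geodesic in the lower tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Airy line ensemble is the evolution in time of the Airy point process. We prove a large deviation principle for it with an explicit rate function. We then determine the geodesic of the directed landscape conditioned on having very small weight. After rescaling, this geodesic converges in law to an explicit algebraic curve multiplied by a single random number, whose density is proportional to $(1-x^2)^{3/2}$.

## 1 Introduction

The Airy line ensemble [PS, CH] is the stationary sequence $\mathcal A_1>\mathcal A_2>\cdots$ of random continuous functions on $\mathbb R$ that is determinantal with kernel
$$K^{\rm ext}(\tau,x;\tau',y)=\begin{cases}\int_0^\infty e^{-\lambda(\tau-\tau')}\mathrm{Ai}(x+\lambda)\mathrm{Ai}(y+\lambda)\,d\lambda,&\tau\ge\tau',\\ -\int_{-\infty}^0 e^{-\lambda(\tau-\tau')}\mathrm{Ai}(x+\lambda)\mathrm{Ai}(y+\lambda)\,d\lambda,&\tau<\tau'.\end{cases}$$
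At any one time it is the Airy point process. Its top line gives the profile of the directed landscape $\mathcal L$ [DOV], the scaling limit of last passage percolation.

Large deviations of these objects govern lower tails in the Kardar–Parisi–Zhang (KPZ) class. A large deviation principle for the Airy point process was predicted in [CGKLT], conjectured in [CG] and proved by Zhong [Zho]. The one-point lower tail rate of the KPZ equation was established by Tsai [Tsa]. For the line ensemble, Dauvergne [Dau] treated deviations of a fixed number of lines. Deviations of Dyson Brownian motion on the global scale were studied in [GZ, Gui].

One also wants to know what the geodesic does on a rare event. In the upper tail it becomes rigid, and its behavior is well understood [Liu, GHZ, DDV]. The lower tail is different. Basu, Ganguly and Sly [BGS] showed that, on a lower tail large deviation event in lattice last passage percolation, the geodesic does not concentrate near any deterministic curve. To our knowledge, its limit has not been identified in any model.

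In this paper we identify this limit for the directed landscape. The main tool is a large deviation principle for the whole line ensemble. Section 1.1 states the results, and Section 1.2 collects the known facts that we use.

### 1.1 Main results

**Definition 1.1.** Let $\mathcal M$ be the space of Radon measures on $\mathbb R$ with the vague topology. Let $\mathcal X=C(\mathbb R,\mathcal M)$, with locally uniform convergence. For $\nu\in\mathcal X$ and $f\in C_c(\mathbb R^2)$, write $\langle f,\nu\rangle=\iint f(\tau,a)\,\nu(\tau)(da)\,d\tau$. For $s\ge1$, put
$$\nu_s(\tau)=s^{-3/2}\sum_{i\ge1}\delta_{\mathcal A_i(\sqrt s\,\tau)/s},\qquad \mathsf a_s(\tau)=\mathcal A_1(\sqrt s\,\tau)/s .$$

**Definition 1.2.** With $a_-=\max(-a,0)$, let
$$\rho_0(a)=\tfrac1\pi a_-^{1/2},\qquad q_0(a)=\tfrac2{3\pi}a_-^{3/2},\qquad U(\rho,a)=\tfrac{\pi^2}3\rho^3+a\rho+q_0(a)\ge0 .$$
If $\nu(\tau)(da)\,d\tau=\rho(\tau,a)\,da\,d\tau$, set
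$$I(\nu)=\inf_u\iint\Big[\tfrac14\rho u^2+U(\rho,a)\Big]da\,d\tau,$$
where $u$ ranges over the distributional solutions of $\rho_\tau+(\rho u)_a=0$. Otherwise set $I(\nu)=\infty$. Subscripts $\tau$ and $a$ denote derivatives throughout.

**Theorem 1.1.** *As $s\to\infty$, $\nu_s$ satisfies a large deviation principle on $\mathcal X$ with speed $s^3$ and good rate function $I$.*

Contraction to $\tau=0$ gives a large deviation principle for the Airy point process. This is the case $\beta=2$ of the problem in [Zho], with $k=s^{3/2}$.

Let $\gamma$ be the geodesic of $\mathcal L$ from $(0,0)$ to $(0,1)$, and put
$$\mathbb Q_s=\mathbb P(\,\cdot\mid\mathcal L(0,0;0,1)\le-s).$$

**Definition 1.3.** For $t\in[0,1]$, define $S=S(t)\in[0,1]$ and $X(t)$ by
$$3S^2-2S^3=t,\qquad X(t)=\big(2S(1-S)\big)^{3/2}.$$
Let $\xi$ have density $\frac8{3\pi}(1-x^2)^{3/2}$ on $[-1,1]$, and let $F$ be its distribution function. Let $\mathsf e$ be an independent exponential variable of mean one.

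**Theorem 1.2.** *Under $\mathbb Q_s$, as $s\to\infty$,*
$$\Big(s^{-1/2}\gamma,\ \tfrac{s^2}4\big(-s-\mathcal L(0,0;0,1)\big)\Big)\ \Longrightarrow\ (\xi X,\ \mathsf e)\qquad\text{in } C[0,1]\times\mathbb R .$$
*Jointly with this, for each $t\in(0,1)$,*
$$s^{-1}\mathcal L(0,0;\gamma(t),t)\ \Longrightarrow\ -S+2S(1-S)(2S-1)\,\xi^2 .$$

So the geodesic stays random in the limit, but its position at one time determines the whole path. We do not treat $\beta\ne2$, nor lattice models at the macroscopic deviations considered in [BGS].

Theorem 1.2 is proved as follows. At time $t$, the conditioning presses two independent line ensembles against each other. We find their optimal shapes explicitly. By log-concavity, the pressure between them is the law of $\gamma(t)$, even given the environment before time $t$. A martingale argument then shows that the quantile of the geodesic cannot change with time.

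Several ingredients are borrowed. The action $I$ and its complex Burgers equation go back to Matytsin [Mat]; see also [Gui, Aba]. The upper bound uses Davies' exponential conjugation [Dav]. The lower bound uses the action of stochastic mechanics [GM]. Parabolic optimal profiles appear in the weak noise theory of the KPZ equation [KMS, LT], which concerns a different regime.

### 1.2 Directed landscape and Dyson Brownian motion

**Proposition 1.1.** *The following facts are known.*

(a) [DOV] *$\mathcal L$ is continuous and has independent increments in time. For $r<t<r'$,*
$$\mathcal L(x,r;y,r')=\max_z\,[\mathcal L(x,r;z,t)+\mathcal L(z,t;y,r')].$$
*Both $\mathcal L(0,0;\cdot,t)$ and $\mathcal L(\cdot,1-t;0,1)$ are distributed as $x\mapsto t^{1/3}\mathcal A_1(t^{-2/3}x)-x^2/t$.*

(b) [DOV] *The geodesic $\gamma$ is a.s. unique and continuous, and its weight is additive over partitions of $[0,1]$. For fixed $t$, $\gamma(t)$ is a.s. the only maximizer of $\mathcal L(0,0;\cdot,t)+\mathcal L(\cdot,t;0,1)$. For $x\le x'$, the difference $\mathcal L(x',r;y,r')-\mathcal L(x,r;y,r')$ is nondecreasing in $y$.*

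(c) [DOV, Corollary 10.7] *The following variable is a.s. finite:*
$$K=\sup_{0\le r<r'\le1}\ \sup_{x,y}\ \frac{\mathcal L(x,r;y,r')+(x-y)^2/(r'-r)}{\log^2(3+|x|+|y|)} .$$

(d) *Any two events of the form $\{\mathcal L\le c\text{ on a given set}\}$, with $c$ continuous, are positively correlated.*

(e) [RRV] *$\log\mathbb P(\mathcal L(0,0;0,1)\le-s)\sim-s^3/12$.*

(f) [BK] *The finite-dimensional distributions of $\mathcal A_1$ are log-concave.*

Part (d) is Harris' inequality for exponential last passage percolation, passed to the limit [DV].

Put $\hbar=s^{-3/2}$ and $\omega=(8N\hbar)^{-1/3}$, and let
$$V(a)=a+\omega^2a^2,\qquad h=-\hbar^2\partial_a^2+V .$$
The operator $h$ has exactly $N$ negative eigenvalues. Let $E_0$ be their sum, and let $\phi_1,\dots,\phi_N$ be the normalized eigenfunctions. Let $\mathsf H=\sum_i h_{x_i}$ act on antisymmetric functions, which we restrict to $\{x_1>\dots>x_N\}$. Its normalized positive ground state $\Psi_0$ is the Slater determinant of the $\phi_j$.

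Let $x(\tau)$ be the stationary reversible diffusion with generator
$$\mathcal G=\hbar(\Delta+2\nabla\log\Psi_0\cdot\nabla)=-\hbar^{-1}\Psi_0^{-1}(\mathsf H-E_0)\Psi_0 .$$
It is the eigenvalue process of a Hermitian Ornstein–Uhlenbeck matrix. Put $\nu_s^N(\tau)=\hbar\sum_i\delta_{x_i(\tau)}$ and $n=\hbar\sum_j\phi_j^2$.

**Proposition 1.2** ([CH, DNV], [AGZ, Section 3.7]). *Fix $s$ and let $N\to\infty$. Then $(x_i)_i$ converges in law to $(\mathcal A_i(\sqrt s\,\cdot)/s)_i$, each line locally uniformly. In particular $\nu_s^N\Rightarrow\nu_s$ in $\mathcal X$. Also $n(a)\to s^{-1/2}K^{\rm ext}(0,sa;0,sa)$ locally uniformly. As $s\to\infty$, this limit tends to $\rho_0(a)$ locally uniformly.*

When $N$ is present, $o(1)$ refers to the limit $N\to\infty$ followed by $s\to\infty$. Constants $C,c$ never depend on $N$ or $s$.

Section 2 proves two exponential bounds. Section 3 rewrites the rate function in terms of the positions of the lines. Theorem 1.1 is proved in Section 4. Section 5 constructs the optimal shapes, and Section 6 proves Theorem 1.2.

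## 2 Exponential bounds for the line ensemble

**Definition 2.1.** A map $T$ is *regular* if it is smooth on $\mathbb R\times(-\infty,\epsilon)$ for some $\epsilon>0$, satisfies $T_a>0$, and equals $a$ outside a bounded set. Let $\nu^T(\tau)$ be the image of $\rho_0\,da$ under $T(\tau,\cdot)$. With $b(y)=y^{-2}+2y-3\ge0$, put
$$J(T)=\iint_{a<0}\Big[\tfrac14\rho_0T_\tau^2+\tfrac12q_0\,b(T_a)\Big]da\,d\tau .$$

**Proposition 2.1.** *For $\alpha,\psi\in C_c^\infty(\mathbb R^2)$,*
$$s^{-3}\log\mathbb E\exp\big(s^3\langle\alpha-\psi_\tau-\psi_a^2,\nu_s^N\rangle\big)\le\Lambda(\alpha)+o(1),$$
*where $\Lambda(\alpha)=\iint[q_0(a-\alpha)-q_0(a)]\,da\,d\tau$. By Fatou's lemma, the same bound holds for $\nu_s$.*

**Proposition 2.2.** *Let $T$ be regular, $f_1,\dots,f_m\in C_c^\infty(\mathbb R^2)$ and $\eta,\delta,L>0$. Each of the following events has probability at least $\exp(-s^3(J(T)+o(1)))$:*

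(a) $\max_l|\langle f_l,\nu_s\rangle-\langle f_l,\nu^T\rangle|\le\eta$;

(b) $\mathsf a_s(\tau)\le T(\tau,0)+\delta$ *for all* $|\tau|\le L$.

### 2.1 A preliminary lemma

For $\alpha\in C_c^\infty(\mathbb R)$, let $\Pi_\alpha$ be the projection onto the negative spectrum of $h-\alpha$. Put $\mathsf k=\hbar^3\sum_j(\phi_j')^2$.

**Lemma 2.1.** *We have $\Pi_\alpha(a,a)\le C\hbar^{-1}e^{\|\alpha\|_\infty-a}$. Suppose that $\beta$ is smooth and vanishes near $-\infty$, and that $\beta,\beta',\beta''$ grow at most polynomially. Then*
$$\int\beta n=\int\beta\rho_0+o(1),\qquad\int\beta\,\mathsf k=\tfrac12\int\beta q_0+o(1),$$
*uniformly over families of $\beta$ with common bounds.*

*Proof.* We have $\Pi_\alpha\le e^{-(h-\alpha)}$ and $V\ge a$. The kernel of $\exp(\hbar^2\partial_a^2-a)$ equals $(4\pi\hbar^2)^{-1/2}e^{-a+\hbar^2/12}$ on the diagonal. The Feynman–Kac formula now gives the first claim. In particular $n\le Ce^{-a}$, so the limit for $n$ follows from Proposition 1.2.

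Let $e=\hbar\sum_jE_j\phi_j^2$, where $h\phi_j=E_j\phi_j$. The eigenvalue equations give
$$\tfrac{\hbar^2}2n''=\mathsf k+Vn-e,\qquad(\mathsf k-Vn+e)'=-V'n .$$
Hence $\mathsf k=\frac{\hbar^2}4n''+\frac12\int_a^\infty V'n$. Integrate against $\beta$ and use $\int_a^\infty\rho_0=q_0$. ∎

### 2.2 Proof of Proposition 2.1

**Step 1.** Let $f=\alpha-\psi_\tau-\psi_a^2$, and let $\alpha,\psi$ be supported in $|\tau|<L$. By the Feynman–Kac formula, the expectation equals $\langle\Psi_0,y(L)\rangle$, where
$$\hbar y_\tau=-\Big(\mathsf H-E_0-\sum_if(\tau,x_i)\Big)y,\qquad y(-L)=\Psi_0 .$$
Put $\tilde y=y\exp(\hbar^{-1}\sum_i\psi(\tau,x_i))$. Integration by parts gives
$$\frac\hbar2\frac d{d\tau}\|\tilde y\|^2=-\Big\langle\tilde y,\Big(\mathsf H-E_0-\sum_i\alpha(\tau,x_i)\Big)\tilde y\Big\rangle .$$
On antisymmetric functions, $\mathsf H-\sum_i\alpha(\tau,x_i)$ is at least the sum of the negative eigenvalues of $h-\alpha(\tau,\cdot)$. It therefore suffices to prove that, for $\alpha=\alpha(\tau,\cdot)$ and uniformly in $\tau$,
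$$\hbar\big[\mathrm{Tr}\,h\Pi_0-\mathrm{Tr}(h-\alpha)\Pi_\alpha\big]\le\int[q_0(a-\alpha)-q_0(a)]\,da+o(1).\tag{2.1}$$

**Step 2.** Choose $M$ with $\alpha=0$ on $(-\infty,-M]$. Take smooth $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ on $[-M,\infty)$ and $\chi_1=0$ on $(-\infty,-M-\delta]$. The IMS localization formula and Lemma 2.1 give
$$\mathrm{Tr}(h-\alpha)\Pi_\alpha=\mathrm{Tr}(h-\alpha)\chi_1\Pi_\alpha\chi_1+\mathrm{Tr}\,h\chi_2\Pi_\alpha\chi_2+O_\delta(\hbar).$$
The operator $\chi_2\Pi_\alpha\chi_2+\chi_1\Pi_0\chi_1$ lies between $0$ and $1$. Its trace against $h$ is therefore at least $\mathrm{Tr}\,h\Pi_0$. So the left side of (2.1) is at most
$$\hbar\,\mathrm{Tr}\,h\chi_1\Pi_0\chi_1-\hbar\,\mathrm{Tr}(h-\alpha)\chi_1\Pi_\alpha\chi_1+o(1).$$

By Lemma 2.1, the first term is $\int\chi_1^2(\frac12q_0+a\rho_0)+o(1)=-\int\chi_1^2q_0+o(1)$.

For the second term, use $V\ge a$ and $0\le\chi_1\Pi_\alpha\chi_1\le1$. It is at most $\hbar$ times the absolute sum of the negative Dirichlet eigenvalues of $-\hbar^2\partial_a^2+a-\alpha$ on $(-M-\delta,\infty)$. By Weyl's law, this tends to $\int_{-M-\delta}^\infty q_0(a-\alpha)\,da$, uniformly over our compact family of $\alpha$. Letting $\delta\to0$ proves (2.1). ∎

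### 2.3 Proof of Proposition 2.2

The idea is to move the ground state by the map $T$.

**Step 1: Extending $T$.** Let $\beta(a)$ increase smoothly from $0$ at $a\le0$ to $1$ at $a\ge\delta'$. Let $\chi(\tau)\in[0,1]$ be smooth, compactly supported and equal to $1$ on $[-L,L]$. Keep $T$ on $a\le0$, and replace $T_a$ on $a>0$ by
$$(1-\beta)T_a+\beta\big[1-\chi+\chi\,\delta'(1+a^2)^{-1}\big].$$
For small $\delta'$, the new map is smooth on $\mathbb R^2$ and satisfies $T<T(\tau,0)+\delta$ whenever $|\tau|\le L$. It equals $a$ for $|\tau|\ge L_0$, for some $L_0$. Its derivatives and $1/T_a$ grow at most polynomially.

Define orthonormal functions by $\phi_j^\tau(T(\tau,a))=\phi_j(a)T_a^{-1/2}$, extended by zero off the range of $T(\tau,\cdot)$. Let $\Psi^\tau$ be their Slater determinant, and let $\mathbb E^\tau$ be expectation under $(\Psi^\tau)^2$. This law is the image of $\Psi_0^2$ under $T(\tau,\cdot)$. It is therefore transported by the velocity field $v$ with $v_i=T_\tau$ at the preimage of $x_i$. Put
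$$\mathcal K=\hbar\int\Big[\langle\Psi^\tau,\mathsf H\Psi^\tau\rangle-E_0+\tfrac14\mathbb E^\tau|v|^2\Big]d\tau .$$

**Step 2: An entropy inequality.** Let $W(\tau,x)\ge0$ be a smooth function of $\tau$ and of finitely many statistics $\sum_i\varphi(\tau,x_i)$, with $\varphi$ smooth and $\varphi_a$ compactly supported. Assume that $W$ is bounded and, after increasing $L_0$, vanishes for $|\tau|\ge L_0$. We claim that
$$\log\mathbb E\exp\Big(-\int W(\tau,x(\tau))\,d\tau\Big)\ge-\hbar^{-2}\mathcal K-\int\mathbb E^\tau W\,d\tau .\tag{2.2}$$

Let $e^g$ solve $\partial_\tau e^g=(\mathcal G-W)e^g$ with $g(-L_0)=0$. The Feynman–Kac formula for the matrix process shows that $g$ is smooth, with bounded derivatives in $x$. Put $g_0=\log(\Psi^\tau/\Psi_0)$ and $z=\nabla(g-g_0)$. We have
$$\partial_\tau g=\mathcal Gg+\hbar|\nabla g|^2-W,\qquad \mathbb E^\tau\mathcal Gg=-2\hbar\,\mathbb E^\tau[\nabla g\cdot\nabla g_0],\qquad\mathbb E^\tau\partial_\tau g_0=0 .$$
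No boundary terms arise. Indeed, after pulling back by $T$, the weight is $\Psi_0^2$, which has Gaussian decay and double zeros on the diagonals. The other factors have polynomial growth and at most simple poles. It follows that
$$\frac d{d\tau}\mathbb E^\tau[g-g_0]=\mathbb E^\tau\big[\hbar|z|^2+v\cdot z-\hbar|\nabla g_0|^2-W\big]\ge-\mathbb E^\tau\Big[\frac{|v|^2}{4\hbar}+\hbar|\nabla g_0|^2+W\Big].$$
The ground state representation gives $\hbar^2\mathbb E^\tau|\nabla g_0|^2=\langle\Psi^\tau,\mathsf H\Psi^\tau\rangle-E_0$. Now integrate over $[-L_0,L_0]$, note that $g_0=0$ at both ends, and apply Jensen's inequality at time $L_0$. This proves (2.2).

**Step 3: The cost.** A change of variables gives
$$\int|(\phi_j^\tau)'|^2=\int T_a^{-2}\Big(\phi_j'-\frac{T_{aa}}{2T_a}\phi_j\Big)^2da .$$
After an integration by parts, the terms containing $T_{aa}$ contribute $O(\hbar^2)$ to $\mathcal K$. By Lemma 2.1,
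$$\mathcal K=\iint\Big[\tfrac12q_0(T_a^{-2}-1)+\rho_0(T-a)+\tfrac14\rho_0T_\tau^2\Big]da\,d\tau+o(1)=J(T)+o(1).$$
The last equality uses $\int\rho_0(T-a)\,da=\int q_0(T_a-1)\,da$.

**Step 4: Choosing $W$.** For (b), take $W=\lambda\sum_iw(\tau,x_i)$, where $w\ge0$ is positive exactly on $\{|\tau|<L,\ a>T(\tau,0)+\delta\}$. Then $\mathbb E^\tau W=0$. Let $\lambda\to\infty$ in (2.2). The resulting event is closed, so the bound survives the limit $N\to\infty$.

For (a), take $W=\lambda\hbar^{-2}d$, where
$$d(\tau)=\sum_l\Big(\int f_l(\tau,\cdot)\,d\big(\nu_s^N(\tau)-\nu^T(\tau)\big)\Big)^2 .$$
Under $\mathbb E^\tau$ the points form a determinantal projection process. So each integral has variance $O(\hbar)$, and it has mean $o(1)$ by Lemma 2.1. Hence $\mathbb E^\tau d=o(1)$. Letting $N\to\infty$ in (2.2), we obtain for every $\lambda,\eta'>0$
$$\mathbb P\Big(\int d\,d\tau\le\eta'\Big)\ge e^{-s^3(J(T)+o(1))}-e^{-\lambda\eta's^3},$$
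where $d$ is now formed with $\nu_s$. Take $\eta'$ small and then $\lambda$ large. ∎

## 3 Basic setups

We now extend $J$ to rough maps. Let $T(\tau,a)$, $a<0$, be measurable and nondecreasing in $a$, and put $\zeta=T-a$. Let $dT$ be the Stieltjes measure of $T(\tau,\cdot)$, and let $T_a$ be the density of its absolutely continuous part. Define
$$E_T(\tau)=\tfrac12\int_{-\infty}^0q_0\,\big(T_a^{-2}da+2\,dT-3\,da\big),\qquad J(T)=\iint\tfrac14\rho_0T_\tau^2\,da\,d\tau+\int E_T\,d\tau .$$
Let $\mathcal T$ be the set of locally integrable such maps with $J(T)<\infty$ and $\zeta(\tau,-\infty)=0$ for a.e. $\tau$. Both $\mathcal T$ and $J$ are convex.

**Lemma 3.1.** *If $\zeta(\tau,-\infty)=0$, then*
$$|\zeta(\tau,a)|\le C\big(E_T(\tau)^{1/2}|a|^{-1/4}+E_T(\tau)|a|^{-3/2}\big),\tag{3.1}$$
$$\int_{-\infty}^0\frac{|a|^{1/2}}{1+|a|}\,\zeta^2\,da\le C(1+\|\zeta\|_\infty)E_T(\tau).\tag{3.2}$$
*Moreover, $J$ is strictly convex on $\mathcal T$.*

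*Proof.* We have $b(1+y)\ge\min(y^2,|y|)$. So we can write $\zeta=\zeta_1+\zeta_2$, both vanishing at $-\infty$, with
$$\int|a|^{3/2}\big((\zeta_1')^2da+|d\zeta_2|\big)\le CE_T .$$
This gives (3.1). For (3.2), use $\zeta^2\le4\zeta_1^2+2\|\zeta\|_\infty|\zeta_2|$. Bound the first term by Hardy's inequality $\int|a|^{-1/2}\zeta_1^2\le16\int|a|^{3/2}(\zeta_1')^2$, and the second by Fubini's theorem.

If equality holds in the convexity inequality for $T$ and $T'$, then $T-T'$ does not depend on $\tau$. Since $E_T+E_{T'}$ is integrable, (3.1) forces $T=T'$. ∎

**Lemma 3.2.** *If $I(\nu)<\infty$, then there is $T\in\mathcal T$ with $J(T)\le I(\nu)$ such that, for a.e. $\tau$, $T(\tau,\cdot)$ maps $\rho_0\,da$ to $\nu(\tau)$ and takes values in its support. The velocity $u$ of finite action is unique $\rho$-a.e.*

*Proof.* Let $u$ have finite action. Since $U\ge a\rho$ for $a>0$, both $\rho$ and $\rho u$ are integrable on $[-L,L]\times[a,\infty)$. Hence $q(\tau,a)=\int_a^\infty\rho$ satisfies $q_\tau=\rho u$, which gives uniqueness. For a.e. $\tau$, $q(\tau,\cdot)$ decreases from $\infty$ to $0$. Let $Y(\tau,\cdot)$ be its generalized inverse, and put $T(\tau,a)=Y(\tau,q_0(a))$.

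Then $\rho(T)T_a=\rho_0$ a.e. Fix $R>0$ and put $y=-T(\tau,-R)$. A change of variables and an integration by parts give
$$\int_{-y}^\infty U\,da=\tfrac12\int_{-R}^0q_0\big(T_a^{-2}da+2\,dT-3\,da\big)+\tfrac4{15\pi}\Big[y_+^{5/2}-R^{5/2}-\tfrac52R^{3/2}(y-R)\Big].$$
The bracket is at least $c\sqrt R\min((y-R)^2,R^2)$. Letting $R\to\infty$, we get $E_T(\tau)\le\int U\,da$ and $\zeta(\tau,-\infty)=0$. By (3.1), $T$ is locally integrable.

For the kinetic term, let $\beta\in C_c^\infty(\mathbb R\times(0,\infty))$ and $B(\tau,m)=\int_0^m\beta(\tau,m')\,dm'$. Integrate
$$\partial_\tau\big[B(\tau,q(\tau,a))-B(\tau,\infty)\mathbb 1_{a<0}\big]$$
over $\tau$ and $a$. The layer cake formula gives
$$\iint Y\beta_\tau\,dm\,d\tau=-\iint\beta(\tau,q)\,\rho u\,da\,d\tau=-\iint\beta\,u(\tau,Y)\,dm\,d\tau .$$
So $Y_\tau=u(\tau,Y)$, and $\iint\rho_0T_\tau^2=\iint\rho u^2$. ∎

Fix an even smooth probability density $\theta$ on $[-1,1]$, and put $\theta_\epsilon=\epsilon^{-1}\theta(\cdot/\epsilon)$. For $T\in\mathcal T$, define $T^\epsilon=a+\zeta^\epsilon$, where
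$$\zeta^\epsilon(\tau,a)=\iint\zeta(\tau-\tau',a-a')\,\theta_\epsilon(\tau')\,\theta_\epsilon(a'-2\epsilon)\,d\tau'da' .$$

**Lemma 3.3.** *Let $T\in\mathcal T$. The function $\zeta^\epsilon$ is bounded on $a\le0$. For every $\eta>0$ there is a regular $T'$ with*
$$J(T')\le J(T)+\eta,\qquad\sup_{a\le0}|T'-T^\epsilon|\le\eta .$$
*Also $\langle f,\nu^{T^\epsilon}\rangle\to\langle f,\nu^T\rangle$ as $\epsilon\to0$, for every $f\in C_c(\mathbb R^2)$.*

*Proof.* The map $T^\epsilon$ is smooth on $a<\epsilon$, with $T_a^\epsilon>0$. The weights $\rho_0$ and $q_0$ increase with $|a|$, so Jensen's inequality gives $J(T^\epsilon)\le J(T)$. By (3.1), $\zeta^\epsilon$ is bounded on $a\le\epsilon/2$ and tends to $0$ as $|\tau|+|a|\to\infty$.

Let $\chi_R=\chi(\tau/\sqrt R)\chi(a/R)$, where $\chi$ is a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $T'=a+(1-\delta)\chi_R\zeta^\epsilon$. For large $R$ this map is regular, and for small $\delta$ it is uniformly close to $T^\epsilon$. By convexity,
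$$J(T')\le J(T^\epsilon)+C_\delta\iint\big[|a|^{1/2}(\partial_\tau\chi_R)^2+|a|^{3/2}(\partial_a\chi_R)^2\big](\zeta^\epsilon)^2 .$$
The bracket is at most $C|a|^{1/2}/(1+|a|)$, and it vanishes when $|\tau|<\sqrt R$ and $|a|<R$. By (3.2), the integral tends to $0$ as $R\to\infty$.

Finally, $T^\epsilon\to T$ in $L^1_{\rm loc}$. If $|a|$ is large and $f(\tau,T^\epsilon(\tau,a))\ne0$, then (3.1) gives $E_{T^\epsilon}(\tau)\ge c|a|^{5/2}$. So the region $|a|\ge R$ contributes at most $CJ(T)/R$ to $\langle f,\nu^{T^\epsilon}\rangle$, and likewise to $\langle f,\nu^T\rangle$. ∎

## 4 Proof of the large deviation principle

We work along an arbitrary sequence $s\to\infty$. We prove exponential tightness in $\mathcal X$. We then prove the local upper and lower bounds in the coarser Hausdorff topology generated by the maps $\langle f,\cdot\rangle$. Theorem 1.1 follows by [DZ, Theorem 4.1.11 and Corollary 4.2.6].

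### 4.1 Exponential tightness

Fix $0\le\varphi\in C_c^\infty(\mathbb R)$, and put $\Phi(\tau)=\int\varphi\,d\nu_s^N(\tau)$. On an interval of length $\delta$, the increments of $\Phi$ are half the difference of a forward and a backward martingale [LZ]. Each has quadratic variation $2s^{-3}\mathsf V$ over the interval, where $\mathsf V$ is the time integral of $\int(\varphi')^2d\nu_s^N(\tau)$.

Apply Proposition 2.1 with $\psi=0$ and with $\alpha$ equal to $\delta^{-2/3}$ times a cutoff of time support $3\delta$. Then $\Lambda(\alpha)\le C$, and so
$$\mathbb P(\mathsf V>\delta^{1/3})\le\exp\big(-s^3(\delta^{-1/3}-C-o(1))\big).$$
By the exponential martingale inequality, the probability that $\mathsf V\le\delta^{1/3}$ and $\Phi$ oscillates by more than $\eta$ is at most $4\exp(-cs^3\eta^2\delta^{-1/3})$. Proposition 2.1 also gives $\mathbb P(\int_0^1\Phi\,d\tau>M)\le e^{-s^3(M-C)}$.

These bounds pass to the limit $N\to\infty$. A union bound over intervals and the Arzelà–Ascoli theorem, applied to a countable dense family of $\varphi$, give exponential tightness.

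### 4.2 Local large deviation upper bound

By Proposition 2.1 and Chebyshev's inequality, the local upper bound at $\nu$ holds with rate
$$\sup_\alpha\big[\langle\alpha,\nu\rangle-\Lambda(\alpha)\big]+\sup_\psi\big[-\langle\psi_\tau+\psi_a^2,\nu\rangle\big].\tag{4.1}$$
By approximation, $\alpha$ may be any bounded Borel function of compact support. Hence the first supremum is infinite unless $\nu$ has a density $\rho$. Pointwise,
$$\alpha\rho-q_0(a-\alpha)+q_0(a)\le U(\rho,a),$$
with equality at $\alpha=a+\pi^2\rho^2$. So the first supremum equals $\iint U$. By the Riesz representation theorem, the second equals $\inf_u\frac14\iint\rho u^2$. Thus (4.1) is $I(\nu)$. In particular, $I$ is lower semicontinuous.

### 4.3 Local large deviation lower bound

Let $I(\nu)<\infty$. By Lemmas 3.2 and 3.3, every neighborhood of $\nu$ contains some $\nu^{T'}$ with $T'$ regular and $J(T')\le I(\nu)+\eta$. Proposition 2.2(a) gives the lower bound, and Theorem 1.1 is proved. ∎

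The topology of $\mathcal X$ does not detect single lines. For the top line we need one more bound.

**Corollary 4.1.** *Let $T\in\mathcal T$ and $\epsilon,\delta>0$. Then*
$$\liminf_{s\to\infty}s^{-3}\log\mathbb P\big(\mathsf a_s(\tau)\le T^\epsilon(\tau,0)+\delta(1+\tau^2)\text{ for all }\tau\big)\ge-J(T).$$
*If $g$ is Lipschitz and each $\nu(\tau)$ is supported in $(-\infty,g(\tau)]$, the same holds with $g$ in place of $T^\epsilon(\cdot,0)$ and $I(\nu)$ in place of $J(T)$.*

*Proof.* Take $T'$ from Lemma 3.3 with $\eta<\delta/3$. Choose $L$ such that $T'(\tau,0)=0$ for $|\tau|\ge L$. Apply Proposition 2.2(b) to $T'$, with $\delta/3$ in place of $\delta$. The event that $\mathsf a_s(\tau)\le\frac\delta3(1+\tau^2)$ for all $\tau$ has probability tending to $1$, by Proposition 1.1(c). The two events are positively correlated by Proposition 1.1(d). Now let $\eta\to0$.

For the second claim, use Lemma 3.2 and $T^\epsilon(\cdot,0)\le g+C\epsilon$. ∎

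## 5 The optimal shape below a parabola

**Proposition 5.1.** *Let $c>1/2$ and $\sigma>0$. Put*
$$g(\tau)=-\sigma+c^2\tau^2,\qquad\ell^2=\frac{\sigma}{c^2(c+1)} .$$
*There are $\nu_*\in\mathcal X$ and a Lipschitz function $\bar g<0$ with the following properties.*

(a) *The support of $\nu_*(\tau)$ is $(-\infty,\bar g(\tau)]$. We have $\bar g\le g$, with equality on $[-\ell,\ell]$.*

(b) $I(\nu_*)=\dfrac{(c+1)\sigma^3}{12c}$.

(c) *For $\varphi\in C_c^\infty(\mathbb R)$ and small $\epsilon$, there is $\nu^\epsilon\in\mathcal X$, supported below $\bar g-\epsilon\varphi$, with*
$$I(\nu^\epsilon)\le I(\nu_*)+\epsilon\,\frac{(c+1)\sigma^2}{4c}\,\mathbb E\varphi(\ell\xi)+O(\epsilon^2).$$

For $c=1$, the value $\sigma^3/6$ matches the known left tail of $\max_\tau(\mathcal A_1(\tau)-\tau^2)$, which is a rescaled GOE Tracy–Widom variable.

*Proof.* The statement is covariant under $(\tau,a,\rho,u)\mapsto(\lambda\tau,\lambda^2a,\lambda\rho,\lambda u)$. So we may take $\ell=2/(c+1)$ and $\sigma=4c^2/(c+1)$. Put
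$$A=2c-1>0,\qquad B=\frac{4c^3}{c+1},\qquad D=B-A^2=\frac{3A+1}{A+3}>0,$$
$$z=Aw-w^{-1}+\tau,\qquad\mathcal R(\tau,w)=z^2-Bw^2 .$$

**Step 1: Solving $\mathcal R(\tau,w)=a$.** Let $w=re^{i\phi}$ lie in the open upper half of the unit disc, and write $z=v+i\kappa$. Exactly one real pair $(\tau,a)=\Theta(w)$ solves the equation. It is given by
$$\kappa=\frac{1+Ar^2}r\sin\phi,\qquad v=\frac{Br^3\cos\phi}{1+Ar^2},\qquad\tau=l(r)\cos\phi,\qquad a=v^2-\kappa^2-Br^2\cos2\phi,\tag{5.1}$$
where $l(r)=(1+Dr^4)/(r(1+Ar^2))$.

The quartic $w^2(\mathcal R-a)$ has leading coefficient $-D$ and constant term $1$. So it has a positive and a negative root. It therefore has at most one root in the upper half-plane, and that root is simple. Hence $\Theta$ is a diffeomorphism onto an open set.

Formulas (5.1) extend $\Theta$ continuously to the boundary, except at $w=0$. On $r=1$ they give
$$\tau=\ell\cos\phi,\qquad a=g(\tau),\qquad2v=g'(\tau),\qquad\kappa=2c\sqrt{1-\tau^2/\ell^2}.\tag{5.2}$$
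The numerator of $l'(r)$ is $-(1-r^2)(1+(1+3A)r^2+ADr^4)$. So $l$ decreases from $\infty$ to $\ell$ on $(0,1]$. The boundary is therefore mapped onto the graph of an even function $\bar g$, equal to $g$ on $[-\ell,\ell]$.

At real $w$ we have $\partial_w\mathcal R=0$, being the limit of $\operatorname{Im}\mathcal R/\operatorname{Im}w$. Hence $\bar g'=\partial_\tau\mathcal R=2v$ there as well. For $\tau>\ell$, this slope lies in $(0,2c^2\ell)$. Also $\bar g(\tau)=O(\tau^{-2})$ at infinity. Thus $\bar g$ is $C^1$, Lipschitz and negative, and $\bar g\le g$.

As $w\to0$ we have $|\tau|+|a|\to\infty$, while $a$ is bounded above. So the image of $\Theta$ is exactly $\Omega=\{a<\bar g(\tau)\}$, and $w(\tau,a)$ is continuous up to the boundary. Implicit differentiation gives $w_\tau+2zw_a=0$, and therefore
$$z_\tau+2zz_a=1\quad\text{in }\Omega .\tag{5.3}$$

Put $\rho=\kappa/\pi$ and $u=2v$ in $\Omega$, and $\rho=v=0$ elsewhere. Let $\nu_*(\tau)=\rho\,da$ and $p=\frac{2\pi^2}3\rho^3$. The imaginary part of (5.3) is the continuity equation. It holds across the graph because $u=\bar g'$ there. This proves (a). By (5.2), the boundary pressure satisfies
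$$\int\varphi(\tau)\,p(\tau,\bar g(\tau))\,d\tau=2c^3\ell\,\mathbb E\varphi(\ell\xi)=\frac{(c+1)\sigma^2}{4c}\,\mathbb E\varphi(\ell\xi).\tag{5.4}$$

**Step 2: The action.** Put $\mathcal E=\rho v^2+U(\rho,a)$ and $\mathsf d=1+|\tau|+|a|^{1/2}$. In $\Omega$, $\mathsf d$ is comparable to $1/r$. By (5.1), on $\{a<0\}$ we have
$$|v|\le C\mathsf d^{-3},\qquad|\pi^2\rho^2+a|\le C\mathsf d^{-2}.$$
Since $U=\frac{\pi^2}3(\rho-\rho_0)^2(\rho+2\rho_0)$ there, it follows that
$$|\rho-\rho_0|\le C\mathsf d^{-2}|a|^{-1/2},\qquad\mathcal E\le C\mathsf d^{-4}|a|^{-1/2}.$$
So $I(\nu_*)=\iint\mathcal E<\infty$.

We evaluate this integral by a scaling identity of Pohozaev type. Put
$$j=\rho u,\qquad q=\int_a^\infty\rho,\qquad m=\pi^2\rho^2+a-v^2,\qquad P=\tfrac32q-\tfrac\tau2j+a\rho .$$
View $\mathcal E$ as a function of $(j,\rho,a)$. Its derivatives in $j$ and $\rho$ are $v$ and $m$. It scales by $\lambda^{3/2}$ under $(j,\rho,a)\mapsto(\lambda j,\lambda^{1/2}\rho,\lambda a)$. With $\mathcal D=\frac\tau2\partial_\tau+a\partial_a$, we have
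$$P_\tau=j-\mathcal Dj,\qquad-P_a=\tfrac12\rho-\mathcal D\rho .$$
Hence $vP_\tau-mP_a=\frac32\mathcal E-\mathcal D\mathcal E$. The real part of (5.3) is $v_\tau=m_a$. We conclude that in $\Omega$
$$3\mathcal E=\partial_\tau\big(vP+\tfrac\tau2\mathcal E\big)+\partial_a\big(a\mathcal E-mP\big).$$
The same identity holds above the graph, where $P=0$ and $\mathcal E=q_0$.

Integrate it over $[-R,R]\times[-R^2,0]$. Since $P=\frac32(q-q_0)+a(\rho-\rho_0)-\frac\tau2j$ is bounded, the flux through the sides of this box is $O(1/R)$. Across the graph, the flux from below minus the flux from above is $-p\,(\bar g-\frac\tau2\bar g')\,d\tau$. On $[-\ell,\ell]$ we have $\bar g-\frac\tau2\bar g'=-\sigma$, and elsewhere the boundary pressure vanishes. So $3I(\nu_*)=\sigma\int p(\tau,\bar g)\,d\tau$, and (5.4) gives (b).

**Step 3: The first variation.** Take $\beta\in C_c^\infty(\mathbb R^2)$ with $\beta(\tau,\bar g(\tau))=-\varphi(\tau)$. Let $\nu^\epsilon(\tau)$ be the image of $\nu_*(\tau)$ under $a\mapsto a+\epsilon\beta(\tau,a)$. At the image point, the density is $\rho/(1+\epsilon\beta_a)$ and the velocity is $u+\epsilon(\beta_\tau+u\beta_a)$. The action therefore changes by
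$$\epsilon\iint_\Omega\big[\rho v\beta_\tau+(2\rho v^2-p)\beta_a+\rho\beta\big]+O(\epsilon^2).$$
Multiplying (5.3) by $z$ and taking imaginary parts gives $(\rho v)_\tau+(2\rho v^2-p)_a=\rho$. So the integral equals $\int\varphi\,p(\tau,\bar g)\,d\tau$, and (5.4) gives (c). ∎

## 6 Proof of the limit theorem for the geodesic

Write $\gamma_s=s^{-1/2}\gamma$. Let $\mathcal F_t$ be the $\sigma$-algebra generated by $\mathcal L$ at times up to $t$. "With high probability" and "in probability" refer to $\mathbb Q_s$ as $s\to\infty$.

For $t\in(0,1)$, put $t_1=t$, $t_2=1-t$ and
$$f_1(x)=s^{-1}\mathcal L(0,0;\sqrt s\,x,t),\qquad f_2(x)=s^{-1}\mathcal L(\sqrt s\,x,t;0,1).$$
The conditioning event is $\{f_1+f_2\le-1\text{ everywhere}\}$.

### 6.1 Some preliminary bounds

**Lemma 6.1.** *Fix $t$ and an integer $n\ge1$. With high probability, $f_1(x)\le1-x^2/(2t)$ for all $x$, and every partition $(r_j)$ of $[0,1]$ into at most $n$ intervals satisfies*
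$$\sum_j\frac{(\gamma_s(r_{j+1})-\gamma_s(r_j))^2}{r_{j+1}-r_j}\le3 .$$
*In particular, $\gamma_s$ is tight in $C[0,1]$.*

*Proof.* By Proposition 1.1(c) and (d), $K$ is tight under $\mathbb Q_s$. This gives the bound on $f_1$. By Proposition 1.1(e), $\mathcal L(0,0;0,1)\ge-2s$ with high probability. On that event, additivity of the weight gives
$$\sum_j\frac{(\gamma(r_{j+1})-\gamma(r_j))^2}{r_{j+1}-r_j}\le2s+nK_+\log^2(3+2\|\gamma\|_\infty).$$
Splitting $[0,1]$ at a maximum point of $|\gamma|$ shows that $\|\gamma\|_\infty\le\sqrt s$ with high probability. The claim follows. The case $n=3$ gives a uniform Hölder bound. ∎

### 6.2 The two line ensembles

For a function $g$, write $[g]_i(x)=t_i^{1/3}g(t_i^{-2/3}x)-x^2/t_i$. Under $\mathbb P$, we may realize $f_i=[\mathsf a_s^i]_i$, where $(\nu_s^i,\mathsf a_s^i)$, $i=1,2$, come from two independent Airy line ensembles.

Put $S_1=S(t)$ and $S_2=1-S_1$, so that $t_i=S_i^2(3-2S_i)$. Apply Proposition 5.1 with
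$$c_i=\frac1{2(1-S_i)},\qquad\sigma_i=S_it_i^{-1/3}.$$
This gives $\nu_*^i$, $g_i$, $\bar g_i$ and $\ell_i$. Put $G_i=[\bar g_i]_i$. Since $(c_i+1)/c_i=3-2S_i$, substitution gives
$$I(\nu_*^i)=\frac{S_i}{12},\qquad\frac{(c_i+1)\sigma_i^2}{4c_i}=\frac{t_i^{1/3}}4,\qquad t_i^{2/3}\ell_i=X(t),\qquad[g_i]_i(x)=-S_i+\frac{2S_i-1}{4S_1^2S_2^2}\,x^2.\tag{6.1}$$
Thus $[g_1]_1+[g_2]_2\equiv-1$. Hence $G_1+G_2\le-1$, with equality on $[-X(t),X(t)]$.

Let $\mathcal C\subset\mathcal X^2$ be the closed set of pairs $(\nu^1,\nu^2)$ such that
$$t_1^{1/3}a_1+t_2^{1/3}a_2\le-1+\frac{x^2}{t_1t_2}\qquad\text{for all }x\text{ and all }a_i\in\operatorname{supp}\nu^i(t_i^{-2/3}x).\tag{6.2}$$
The conditioning event is $\{(\nu_s^1,\nu_s^2)\in\mathcal C\}$.

**Lemma 6.2.** *The pair $(\nu_*^1,\nu_*^2)$ is the only element of $\mathcal C$ with $I(\nu^1)+I(\nu^2)\le1/12$. For all $L,\delta>0$, with high probability,*
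$$G_1-\delta\le f_1\le-1-G_2+\delta\qquad\text{on }[-L,L].\tag{6.3}$$

*Proof.* Suppose that there is a second such pair. Represent both pairs by maps as in Lemma 3.2, and take the midpoints $T^1,T^2$. By strict convexity, $J(T^1)+J(T^2)<1/12$. For a.e. $x$, the values of $T^1$ and $T^2$ still satisfy the linear inequality in (6.2).

Mollify $T^i$ at scale $\epsilon_i=\epsilon t_i^{-2/3}$, so that the two mollifiers agree in the variable $x$. Then
$$\sum_i\big[(T^i)^{\epsilon_i}(\cdot,0)\big]_i\le-1+C\epsilon .$$
The functions $(T^i)^{\epsilon_i}(\cdot,0)$ are bounded. So if we add $\delta(1+\tau^2)$ to each, with $\delta$ small enough, the sum stays below $-1+2C\epsilon$. By Corollary 4.1 and independence,
$$\mathbb P\big(\mathcal L(0,0;0,1)\le-(1-2C\epsilon)s\big)\ge\exp\big(-s^3(J(T^1)+J(T^2)+o(1))\big).$$
For small $\epsilon$, this contradicts Proposition 1.1(e).

By Theorem 1.1, goodness of $I$ and Proposition 1.1(e), it follows that $\nu_s^i\to\nu_*^i$ in $\mathcal X$ in probability. Each $\nu_*^i(\tau)$ charges every neighborhood of $\bar g_i(\tau)$. By compactness, $f_i\ge G_i-\delta$ on $[-L,L]$ with high probability. The upper bound in (6.3) follows from $f_1\le-1-f_2$. ∎

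### 6.3 The position of the geodesic at one time

**Proposition 6.1.** *For each $t\in(0,1)$,*
$$\sup_x\big|\mathbb Q_s(\gamma_s(t)\le x\mid\mathcal F_t)-F(x/X(t))\big|\to0\quad\text{in probability}.$$
*Moreover, the pair $\big(\gamma_s(t),\frac{s^2}4(-s-\mathcal L(0,0;0,1))\big)$ converges in law to $(\xi X(t),\mathsf e)$.*

*Proof.* Let $\mu$ be the law of $\xi X(t)$. Fix $x_0$ with $|x_0|<X(t)$. Consider functions $\varphi=y_1\mathbb 1_{(-\infty,x_0]}+y_2\mathbb 1_{(x_0,\infty)}$, and put
$$\mathsf W(\varphi)=s^{-3}\log\mathbb P(f_2\le-1-f_1-\varphi\text{ everywhere}\mid\mathcal F_t).$$
By independence and Proposition 1.1(f), $\mathsf W$ is concave in $\varphi$.

**Step 1: Upper bound at $\varphi=0$.** On (6.3), $\mathsf W(0)$ is at most
$$s^{-3}\log\mathbb P(f_2\le-1-G_1+\delta\text{ on }[-L,L]).$$
This event is a closed condition on $\nu_s^2$. As $L\uparrow\infty$ and $\delta\downarrow0$, these closed sets decrease to $\{\nu:(\nu_*^1,\nu)\in\mathcal C\}$. By Lemma 6.2, the infimum of $I$ over the latter set is $S_2/12$. Theorem 1.1 and [DZ, Lemma 4.1.6] show that, for every $\eta'>0$, with high probability,
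$$\mathsf W(0)\le-S_2/12+\eta'.\tag{6.4}$$

**Step 2: Lower bound.** Fix $\varphi$ and $\eta>0$, and take $L=\sqrt6$. Choose $\tilde\varphi\in C_c^\infty(\mathbb R)$ with $\tilde\varphi\ge\varphi+\eta$ on $[-L,L]$ and $\mu(\tilde\varphi)\le\mu(\varphi)+2\eta$. By Proposition 5.1(c), (6.1) and Corollary 4.1, for small $\epsilon>0$ and every $\delta>0$, the event
$$f_2(x)\le G_2(x)-\epsilon\tilde\varphi(x)+\delta(1+x^2)\quad\text{for all }x\tag{6.5}$$
has $\mathbb P$-probability at least $\exp\big(-s^3(S_2/12+\frac\epsilon4\mu(\tilde\varphi)+C\epsilon^2+o(1))\big)$.

Take $\delta\le\min(1,\epsilon\eta/(2+L^2))$. We check that, with high probability, the right side of (6.5) is at most $-1-f_1-\epsilon\varphi$.

- On $[-L,L]$, this follows from (6.3).
- For $|x|>L$, Lemma 6.1 gives $-1-f_1\ge1$. Since $G_2\le-x^2/t_2$, the right side of (6.5) is at most $\delta+\epsilon\|\tilde\varphi\|_\infty$. This suffices when $\epsilon$ is small.

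Combine this with (6.4), and apply the result to both $\varphi$ and $-\varphi$. For each sufficiently small $\epsilon$, with high probability,
$$\mathsf W(\pm\epsilon\varphi)-\mathsf W(0)\ge\mp\tfrac\epsilon4\mu(\varphi)-\epsilon\eta .\tag{6.6}$$

**Step 3: Passing to the microscopic scale.** Put $\epsilon_s=4s^{-3}$. For $\epsilon_s<\epsilon$, concavity gives
$$\frac{\mathsf W(\epsilon\varphi)-\mathsf W(0)}\epsilon\le\frac{\mathsf W(\epsilon_s\varphi)-\mathsf W(0)}{\epsilon_s}\le\frac{\mathsf W(0)-\mathsf W(-\epsilon\varphi)}\epsilon .$$
By (6.6), $s^3(\mathsf W(\epsilon_s\varphi)-\mathsf W(0))\to-\mu(\varphi)$ in probability.

Let $D_1$ and $D_2$ be the infima of $\epsilon_s^{-1}(-1-f_1-f_2)$ over $(-\infty,x_0]$ and $(x_0,\infty)$. Put $\pi_0=F(x_0/X(t))\in(0,1)$. We have shown that, for $y_1,y_2\ge0$,
$$\mathbb Q_s(D_1\ge y_1,\ D_2\ge y_2\mid\mathcal F_t)\to e^{-\pi_0y_1-(1-\pi_0)y_2}\quad\text{in probability}.$$
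So, given $\mathcal F_t$, the variables $D_1,D_2$ are asymptotically independent exponentials of rates $\pi_0$ and $1-\pi_0$. Now
$$\{D_1<D_2\}\subseteq\{\gamma_s(t)\le x_0\}\subseteq\{D_1\le D_2\},\qquad\min(D_1,D_2)=\tfrac{s^2}4\big(-s-\mathcal L(0,0;0,1)\big).$$
For the limiting exponentials, the event $\{D_1<D_2\}$ has probability $\pi_0$ and is independent of the minimum, which has mean one. This gives both claims at $x_0$. Uniformity in $x$ follows from monotonicity and the continuity of $F$. ∎

### 6.4 Proof of Theorem 1.2

It remains to link different times. Write $F_r(x)=F(x/X(r))$. Fix $0<r_0<r_*<1$ and $y\in(-1,1)$, and put
$$\mathcal B=\{\gamma_s(r_0)\le yX(r_0)\},\qquad M_r=\mathbb Q_s(\mathcal B\mid\mathcal F_r).$$
We show that the martingale $M$ is asymptotically constant on $[r_0,r_*]$.

**Step 1: The event $\mathcal B$ seen at a later time.** For $r\in(r_0,1)$, let $Z_r(z)$ be the rightmost maximizer of
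$$x\mapsto\mathcal L(0,0;x,r_0)+\mathcal L(x,r_0;z,r),$$
and let $Z_{r_0}$ be the identity. The map $Z_r$ is $\mathcal F_r$-measurable. By Proposition 1.1(b), it is nondecreasing, and $\gamma(r_0)=Z_r(\gamma(r))$ a.s. So $\mathcal B$ is a.s. the event that $\gamma_s(r)$ lies in an $\mathcal F_r$-measurable left half-line. Call its endpoint $\Gamma_r\in[-\infty,\infty]$. Proposition 6.1 gives
$$M_r=F_r(\Gamma_r)+o(1),\qquad M_{r_0}=F(y)+o(1).\tag{6.7}$$
Here and below, $o(1)$ denotes a bounded random variable that tends to $0$ in probability.

**Step 2: Increments of $M$.** Let $r_0\le r<r'\le r_*$. Put
$$\Delta=\min\big(1,|\gamma_s(r')-\gamma_s(r)|\big),\qquad e=\mathbb E_{\mathbb Q_s}[\Delta^2\mid\mathcal F_{r'}].$$
For $\vartheta\in(0,1]$, on $\{\Delta<\vartheta\}$ we have the implications
$$\gamma_s(r')\le\Gamma_r-\vartheta\ \Longrightarrow\ \mathcal B\ \Longrightarrow\ \gamma_s(r')\le\Gamma_r+\vartheta .$$
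Condition on $\mathcal F_{r'}$, and apply Proposition 6.1 at time $r'$ and Markov's inequality. Uniformly in $\vartheta$,
$$F_{r'}(\Gamma_r-\vartheta)-e\vartheta^{-2}-o(1)\le M_{r'}\le F_{r'}(\Gamma_r+\vartheta)+e\vartheta^{-2}+o(1).$$
The function $F_r(x)$ is Lipschitz in $(r,x)\in[r_0,r_*]\times\mathbb R$. Optimizing over $\vartheta$ and using (6.7), we get
$$|M_{r'}-M_r|\le C\big(e^{1/3}+r'-r\big)+o(1).$$

**Step 3: Conclusion.** Divide $[r_0,r_*]$ into $n$ equal intervals, with corresponding variables $e_j$. By Lemma 6.1, $\limsup_s\sum_j\mathbb E_{\mathbb Q_s}e_j\le3/n$. Orthogonality of martingale increments, followed by the inequalities of Jensen and Hölder, gives
$$\limsup_{s\to\infty}\mathbb E_{\mathbb Q_s}(M_{r_*}-M_{r_0})^2\le Cn^{1/3}(3/n)^{2/3}+C/n .$$
Let $n\to\infty$. By (6.7), $F_{r_*}(\Gamma_{r_*})\to F(y)$, and so $\Gamma_{r_*}\to yX(r_*)$ in probability. Since $\gamma_s(r_*)$ has a continuous limit law, the symmetric difference of the events
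$$\{\gamma_s(r_0)\le yX(r_0)\}\quad\text{and}\quad\{\gamma_s(r_*)\le yX(r_*)\}$$
has probability tending to $0$. This holds for every $y\in(-1,1)$. Therefore
$$\frac{\gamma_s(r_0)}{X(r_0)}-\frac{\gamma_s(r_*)}{X(r_*)}\to0\quad\text{in probability}.$$
Together with Proposition 6.1 and the tightness in Lemma 6.1, this proves the first assertion of Theorem 1.2.

For the second, note that $s^{-1}\mathcal L(0,0;\gamma(t),t)=f_1(\gamma_s(t))$. The functions $G_1$ and $-1-G_2$ in (6.3) are continuous, and both equal $[g_1]_1$ on $[-X(t),X(t)]$. By (6.1), the limit is
$$[g_1]_1(\xi X(t))=-S+2S(1-S)(2S-1)\xi^2 .\qquad∎$$
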